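\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}

\title[Resonances of manifolds with a conic end]{Resonances determine a generic manifold with a conic end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a manifold that is an exact cone outside a compact set, the resolvent of the Laplacian branches at zero energy, with one exponent for each eigenvalue of the cross-section. When these exponents are rationally independent, we show that the resonances, or equivalently the scattering phase, determine the whole scattering matrix up to a constant choice of signs. They then determine the manifold up to isometry, unless it has a hidden symmetry. In every dimension $n\geq3$ and for every topological type, this gives a residual set of smooth metrics that are determined by their resonances among all compact perturbations of the same cone. Two metrics from these residual sets with the same resonances are isometric, with nothing assumed about their dimensions, topologies or cross-sections.
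\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Melrose and Zworski \cite{MZ}, the scattering matrix of an asymptotically conic manifold quantizes the time-$\pi$ geodesic flow of the cross-section. Charalambous and Waters \cite{CW} recently computed it on co-closed $p$-forms modulo smoothing operators. When the end is an exact cone, these descriptions involve only the cross-section, and the entire interior is hidden in the smoothing remainder. We ask how much of the interior survives in the two scalar invariants of that remainder, the resonances and the scattering phase. This is the scattering form of the question whether one can hear the shape of a drum. For the Laplacian on functions, we prove that generically all of it survives.

A \emph{manifold with a conic end} is a complete connected Riemannian manifold $(M,g)$ without boundary, of dimension $n\geq3$, which is the disjoint union of a compact set $K$ and an end
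\[
Z=(R,\infty)\times N,\qquad g|_Z=dr^2+r^2h_0,
\]
where $(N,h_0)$ is closed and connected. Let $0=\sigma_0<\sigma_1\leq\cdots$ be the eigenvalues of $\Delta_N$, and put
\[
\ell_j=\sqrt{\left(\frac n2-1\right)^2+\sigma_j}.
\]
These are the Bessel orders of \cite{CW} for $p=0$. The resolvent $(\Delta-\lambda^2)^{-1}$ continues meromorphically to the Riemann surface of $\log\lambda$. Its poles on all sheets, counted with multiplicity, are the \emph{resonances}. The argument of the determinant of the scattering matrix $S(\lambda)$ is the \emph{scattering phase}. We call the cone \emph{incommensurable} if
\[
1,\ \ell_1,\ \ell_2,\ \dots\quad\text{are linearly independent over }\Q .
\]
If $\Delta_N$ has simple spectrum, this holds for all but countably many constant multiples of $h_0$.

Theorem~\ref{main} shows that on an incommensurable cone the resonances determine every matrix element of $S(\lambda)$, up to the signs of the eigenfunctions of $\Delta_N$. It also shows that they determine $(M,g)$ under either of two conditions, imposed on only one of the manifolds being compared. The first says that $M$ has no nontrivial decomposition into equidistant compact sets. The second concerns only a thin collar next to $Z$ and leaves the interior arbitrary. Theorem~\ref{generic} shows that incommensurability and the second condition are generic, and that for generic metrics the cone need not be known in advance.

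The full scattering matrix at all energies is known to determine a manifold whose end is given; see Isozaki and Lassas \cite{IL}. Joshi and S\'a Barreto \cite{JSB} recover asymptotics of the metric from one energy. Much less is known about the scalar data. There are uniqueness theorems from resonances in one dimension and under rotational symmetry \cite{Kor,IK}, for the ball \cite{HZ}, and for some symmetric analytic obstacles \cite{Zel}. Hyperbolic surfaces are determined up to finitely many possibilities \cite{BJP}. In the other direction, there are continuous families of non-isometric metrics on $\mathbb R^n$, Euclidean at infinity, with equal resonances and phases \cite{GPS}. See \cite{DH} for a survey, and \cite{Chr,Par,BY} for the phase and the resonances on conic ends. We know of no earlier theorem in which resonances determine a generic smooth metric in dimension greater than one.

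The proof writes the resonances as the zeros of a determinant that is affine in each of the powers $\lambda^{2\ell_j}$. Its coefficients are the principal minors of a symmetric matrix holomorphic in $\lambda^2$. Rational independence lets us read off these minors one at a time, and they determine the matrix up to signs, as in Engel and Schneider \cite{ES}. Rationally independent edge lengths play a similar part for quantum graphs in the work of Gutkin and Smilansky \cite{GS}. Our growth estimates for determinants are of the kind used in \cite{Vod,PZ}. The last step is a form of the boundary control method \cite{BK}. It follows Belishev's idea \cite{Bel} of recovering a manifold from data known only up to unitary equivalence by repeatedly taking metric neighborhoods.

\section{Methods}

All cones in this section are incommensurable. We compare $M$ with a second manifold $M'$, and a prime always marks an object belonging to $M'$. Rescaling both metrics by the same constant and enlarging $K$ or $K'$, we take $R=R'=1$.

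\subsection{The outgoing problem on the conic end}

We use the variables
\[
\lambda=i\kappa,\qquad \kappa=e^\zeta,\qquad z=\kappa^2,\qquad \zeta\in\C .
\]
The physical sheet is $|\Im\zeta|<\pi/2$, and $\lambda>0$ corresponds to $\Im\zeta=-\pi/2$. Let $\phi_j$ be real orthonormal eigenfunctions of $\Delta_N$. By Weyl's law, $\ell_j$ is comparable to $j^{1/(n-1)}$ for large $j$.

In Appendix~\ref{bessel} we construct functions $p_j(z,r)$ and $q_j(z,r)$, entire in $z$ and real for real $z$, such that $p_j\phi_j$ and $q_j\phi_j$ solve $(\Delta+z)u=0$ on $Z$. They satisfy
\begin{equation}\label{pq}
p_j(0,r)=\frac{r^{\ell_j-\ell_0}}{2\ell_j},\qquad q_j(0,r)=r^{-\ell_j-\ell_0},\qquad
q_j\partial_rp_j-p_j\partial_rq_j=r^{1-n}.
\end{equation}
The outgoing solution, a nonzero multiple of $r^{-\ell_0}K_{\ell_j}(\kappa r)$, is $k_j=q_j+w_j(\zeta)p_j$, where
\begin{equation}\label{w}
w_j=\beta_j\kappa^{2\ell_j}+\alpha_jz^{m_j}\quad(j\geq1),\qquad
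w_0=\begin{cases}\beta_0\kappa^{n-2},&n\text{ odd},\\ \beta_0\kappa^{n-2}(\zeta-\log2),&n\text{ even}.\end{cases}
\end{equation}
The constants are real, $\beta_j\neq0$, and $m_j\geq1$ is the integer nearest to $\ell_j$.

Write $[u]=(u,\partial_ru)|_{r=1}$ for Cauchy data. For $z\in\C$ and a rapidly decreasing sequence $w$, define
\begin{gather*}
L(z,w):H^2(K)\oplus H^{3/2}(N)\longrightarrow L^2(K)\oplus H^{3/2}(N)\oplus H^{1/2}(N),\\
L(z,w)(u,b)=\Big((\Delta+z)u,\ [u]-\sum_jb_j[q_j+w_jp_j]\phi_j\Big),\qquad b=\sum_jb_j\phi_j .
\end{gather*}
Put $L(\zeta)=L(e^{2\zeta},w(\zeta))$ and $L_0=L(0,0)$. When $L(z,w)$ is invertible, define $A(z,w):H^{1/2}(N)\to H^{3/2}(N)$ by
\begin{equation}\label{defA}
A(z,w)a=-b,\qquad\text{where}\quad L(z,w)(u,b)=\Big(0,\ \sum_ja_j[p_j]\phi_j\Big).
\end{equation}
We identify operators with their matrices in the basis $\phi_j$, and sequences with diagonal matrices.

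\begin{lem}\label{fredholm}
The family $L(\zeta)$ is entire and Fredholm of index zero, and it is invertible for $|\Im\zeta|\leq\pi/2$. As $\Re\zeta\to-\infty$ with $\Im\zeta$ bounded, it tends in norm to the invertible operator $L_0$. The matrix $A(z,w)$ is symmetric, and for every rapidly decreasing sequence $c$,
\begin{equation}\label{detA}
\det\big(L(z,w)^{-1}L(z,w+c)\big)=\det\big(\Id+cA(z,w)\big).
\end{equation}
\end{lem}

\begin{proof}
Eliminating $b$ reduces $L_0$ to the Laplacian on $K$ with boundary operator $\partial_r+\ell_0+(\Delta_N+\ell_0^2)^{1/2}$. This problem is elliptic and coercive, so it is invertible. By \eqref{estq} and \eqref{estw}, $L(\zeta)-L_0$ is entire and compact, and it tends to zero in the stated limit.

An element of $\ker L(\zeta)$ gives a solution of $(\Delta+z)u=0$ on $M$ equal to $\sum b_jk_j\phi_j$ on $Z$. For $|\Im\zeta|<\pi/2$ this solution is in $L^2$, so it vanishes. For $\Im\zeta=\pm\pi/2$ its total flux through $\partial K$ is zero, while all nonzero $b_j$ contribute flux of the same strict sign. Hence $b=0$, and $u=0$ by unique continuation.

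Let $u_k$ be the solution in \eqref{defA} with $a=\phi_k$. Green's formula for $u_j,u_k$ on $K$ and the Wronskian in \eqref{pq} give $A_{jk}=A_{kj}$. Finally, put $Xa=(0,\sum a_j[p_j]\phi_j)$ and $Y(u,b)=b$. Then $L(z,w+c)=L(z,w)-XcY$ and $A=-YL(z,w)^{-1}X$. Cyclicity of the determinant gives \eqref{detA}.
\end{proof}

By analytic Fredholm theory $L(\zeta)^{-1}$ is meromorphic, and it continues the resolvent. The Jordan chains of $L$ correspond to the generalized resonant states. Thus the multiplicity of a resonance at $\zeta_0$ is
\[
\mu(\zeta_0)=\frac1{2\pi i}\operatorname{tr}\oint_{\zeta_0}L(\zeta)^{-1}\partial_\zeta L(\zeta)\,d\zeta .
\]
Define
\[
D(\zeta)=\det\big(L(\zeta)^{-1}L(\zeta+i\pi)\big).
\]
The Gohberg--Sigal multiplicity is additive under products \cite[Appendix~C]{DZ}, so
\begin{equation}\label{divisor}
\operatorname{ord}_\zeta D=\mu(\zeta+i\pi)-\mu(\zeta).
\end{equation}

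For $\lambda>0$, the scattering matrix is defined by requiring that
\[
r^{-\ell_0}\Big(H^{(2)}_{\ell_k}(\lambda r)\phi_k+\sum_jS_{jk}(\lambda)H^{(1)}_{\ell_j}(\lambda r)\phi_j\Big)
\]
extend to a solution of $(\Delta-\lambda^2)u=0$ on $M$. Up to a constant diagonal conjugation, this is the absolute scattering matrix of \cite{CW} for $p=0$. Take $\zeta=\log\lambda-i\pi/2$ and $c=w(\zeta+i\pi)-w(\zeta)$. Apart from the factor $r^{-\ell_0}$, the functions $k_j(\zeta)$ and $k_j(\zeta+i\pi)$ are multiples of $H^{(1)}_{\ell_j}$ and $H^{(2)}_{\ell_j}$. Their difference $c_jp_j$ is a multiple of $H^{(1)}_{\ell_j}+H^{(2)}_{\ell_j}$. It follows that $S(\lambda)$ is diagonally conjugate to $\Id+Ac$. By \eqref{detA},
\begin{equation}\label{detS}
\det S(\lambda)=D(\log\lambda-i\pi/2).
\end{equation}

\subsection{The scattering determinant}

\begin{lem}\label{growth}
If $M$ and $M'$ have the same resonances, then $D=e^\psi D'$ with $\psi$ an entire function of exponential type in $\zeta$.
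\end{lem}

\begin{proof}
By \eqref{divisor}, $D=e^\psi D'$ with $\psi$ entire. Let $\tau\geq1$ and $|\zeta|\leq\tau$. The constant $C$ below is independent of $\tau$ and may change from line to line.

Put $T(\zeta)=L_0^{-1}L(\zeta)-\Id$. The operator $L(\zeta)-L_0$ consists of $z$ times the embedding $H^2(K)\to L^2(K)$ and two diagonal operators. By \eqref{estq}, \eqref{estw} and Weyl's law, the singular values of $T$ satisfy
\[
s_k(T)\leq\exp(e^{C\tau})\quad\text{for all }k,\qquad
s_k(T)\leq e^{C\tau}k^{-1/n}\quad\text{for }k\geq e^{C\tau}.
\]
Hence $\prod_k(1+s_k(T)^{2n})\leq\exp(e^{C\tau})$. The entire function $d(\zeta)=\det(\Id-T^{2n})$ is not identically zero, because $\|T\|<1$ for $\zeta\ll0$. The standard determinant inequalities \cite[Appendix~B]{DZ} give
\[
|d(\zeta)|\leq\exp(e^{C\tau}),\qquad \|L(\zeta)^{-1}\|\leq\frac{\exp(e^{C\tau})}{|d(\zeta)|}.
\]
Apply Cartan's minimum modulus theorem \cite[Chapter~I]{Lev} to the product of $d$, $d'$ and their translates by $i\pi$. For each large $\tau$ we obtain a circle about $0$, with radius in $[\tau,2\tau]$, on which the inverses of $L(\zeta)$, $L(\zeta+i\pi)$, $L'(\zeta)$ and $L'(\zeta+i\pi)$ have norm at most $\exp(e^{C\tau})$.

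By \eqref{estw}, the $j$th singular value of $L(\zeta+i\pi)-L(\zeta)$ is at most $\exp(e^{C\tau}-\ell_j)$. On the circle, therefore,
\[
\pm\log|D(\zeta)|\leq\sum_j\log\big(1+\exp(e^{C\tau}-\ell_j)\big)\leq e^{C_1\tau},
\]
and the same holds for $D'$. This bounds $\Re\psi$ on the circle. The Borel--Carath\'eodory inequality then gives
\begin{equation}\label{psibound}
|\psi(\zeta)|\leq C e^{C|\zeta|}. \qedhere
\end{equation}
\end{proof}

We next expand at zero energy. The matrix $B(z)=A(z,0)$ is holomorphic and bounded near $z=0$, and it is real for real $z$. For a finite set $I$ of indices, let $B_I$ be the corresponding principal minor and let $w_I=\prod_{j\in I}w_j$, with $B_\emptyset=w_\emptyset=1$. Then $|B_I(z)|\leq C^{|I|}$. For small $z$ and for $\Re\zeta\ll0$ respectively, define
\begin{equation}\label{F}
F(z,w)=\det\big(\Id+wB(z)\big)=\sum_Iw_IB_I(z),\qquad J(\zeta)=F\big(e^{2\zeta},w(\zeta)\big).
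\end{equation}
By \eqref{detA},
\begin{equation}\label{DJ}
D(\zeta)=J(\zeta+i\pi)/J(\zeta).
\end{equation}

Let $\Sigma$ be the additive monoid generated by $1$ and all the numbers $2\ell_j$ and $2\ell_j'$. It has finitely many elements in each bounded interval. Let $\cR$ be the ring of formal series $\sum_{a\in\Sigma}Q_a(\zeta)\kappa^a$, with each $Q_a$ a polynomial. By \eqref{estw}, up to an error $O(|\kappa|^a)$ only finitely many terms of \eqref{F} contribute to $J$. So $J$ has an asymptotic expansion in $\cR$, with leading term $1$, as $\Re\zeta\to-\infty$ in any horizontal strip. Such an expansion is unique, and we denote it by $J$ also.

\begin{prop}\label{finite}
If $M$ and $M'$ have the same resonances, then in $\cR$
\[
\log J-\log J'=E+G,
\]
where $E\in\C[[z]]$ and $G$ has finitely many terms.
\end{prop}

\begin{proof}
Write $\log J-\log J'=\sum Q_a(\zeta)\kappa^a$. By \eqref{DJ}, after subtracting a multiple of $2\pi i$, the function $\psi$ of Lemma~\ref{growth} has the expansion
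\[
\psi(\zeta)\sim\sum_a\big(e^{i\pi a}Q_a(\zeta+i\pi)-Q_a(\zeta)\big)e^{a\zeta},\qquad\zeta\to-\infty .
\]
Let $a_0$ exceed the constant $C$ in \eqref{psibound}, and subtract from $\psi$ the terms with $a\leq a_0$. The remainder is entire of exponential type. Its indicator function $h$ satisfies $h(0)\leq a_0$ and $h(\pi)<-a_0$. A nonzero function of exponential type has $h(0)+h(\pi)\geq0$ \cite[Chapter~I]{Lev}, so the remainder vanishes.

Thus $e^{i\pi a}Q_a(\zeta+i\pi)=Q_a(\zeta)$ for $a>a_0$. If $Q_a\neq0$, the leading coefficients show that $a$ is an even integer. Then $Q_a$ is periodic, hence constant.
\end{proof}

\subsection{Principal minors and Cauchy data}

For the rest of this section we assume that $N$ and $N'$ are isospectral. Then $n=n'$ and $\ell_j=\ell_j'$. Put $\omega_j=\kappa^{2\ell_j}$ for $j\geq1$. By incommensurability, distinct monomials in $\kappa,\omega_1,\omega_2,\dots$ have distinct exponents. Hence
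\[
\cR=\C[\zeta][[\kappa,\omega_1,\omega_2,\dots]],
\]
and we may treat $\zeta$, $\kappa$ and the $\omega_j$ as independent variables.

\begin{prop}\label{minors}
If $M$ and $M'$ have the same resonances, then $B_I(z)=B_I'(z)$ for every finite set $I$ and all small $z$.
\end{prop}

\begin{proof}
We have $J=e^{E+G}J'$. Let $t$ be one of the variables $\zeta,\omega_1,\omega_2,\dots$. By \eqref{w} and \eqref{F}, both $J$ and $J'$ are affine in $t$. The left side of
\[
J'\partial_tJ-J\partial_tJ'=JJ'\,\partial_tG
\]
is therefore independent of $t$. The three factors on the right are polynomials in $t$ over an integral domain. If $\partial_tG\neq0$, then $J$ and $J'$ have degree zero in $t$. The left side then vanishes and the right side does not. Hence $\partial_tG=0$ for every such $t$, and $G$ is a polynomial in $\kappa$ alone. Moving its even part into $E$, we may assume that $G$ is odd. If $n$ is even, no odd power of $\kappa$ occurs in $J$ or $J'$, so $G=0$.

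Since $m_j\geq1$ and $m_j\to\infty$, the substitution $\omega_j\mapsto\beta_j\omega_j+\alpha_jz^{m_j}$ is an automorphism of $\cR$. We may therefore compare the coefficients of $w_I$ in $J=e^{E+G}J'$. For $0\notin I$ this gives
\begin{equation}\label{coeff}
B_I+w_0B_{I\cup\{0\}}=e^{E+G}\big(B'_I+w_0B'_{I\cup\{0\}}\big).
\end{equation}
The elements $1$ and $w_0$ are linearly independent over $\C[[z]]$. If $G=0$, the case $I=\emptyset$ gives $e^E=1$, and the proposition follows.

It remains to prove that $G=0$ when $n$ is odd. Constants are harmonic on $M$ and $p_0(0,r)$ is constant, so $B_{00}(0)=0$. Likewise $B'_{00}(0)=0$. By \eqref{coeff} with $I=\emptyset$, the series $E+G$ is convergent, real and $O(\kappa^n)$. Thus $G$ is either zero or a real polynomial of degree at least $3$. Moreover, \eqref{coeff} is now an identity between holomorphic functions of $\kappa$ near $0$. Replacing $\kappa$ by $-\kappa$ changes only the signs of $w_0$ and $G$. Multiply by $w_I(\zeta)$ and sum over $I$ to obtain
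\[
F(z,\pm w_0,w_1,w_2,\dots)=e^{E\pm G}F'(z,\pm w_0,w_1,w_2,\dots).
\]
Divide these two identities and use \eqref{detA}. The result is
\begin{equation}\label{s00}
s=e^{-2G}s',\qquad\text{where}\quad s(\kappa)=1-2w_0A_{00}\big(z,w(\zeta)\big).
\end{equation}
The functions $s$ and $s'$ are holomorphic for $\Re\kappa>0$, so \eqref{s00} holds in that half-plane. Neither vanishes identically, since both tend to $1$ as $\kappa\to0$.

Let $\chi(r)$ be smooth, equal to $0$ near $K$ and to $1$ for $r\geq2$. Put $f=[\Delta,\chi]p_0\phi_0$. The solution in \eqref{defA} with $a=\phi_0$ is $u_0=\chi p_0\phi_0-(\Delta+z)^{-1}f$, and Green's formula gives $A_{00}=\int_Mu_0f$. For $\Re\kappa\geq1$ we have $\|(\Delta+z)^{-1}\|\leq1$. Hence $s$ and $s'$ are $O(e^{C|\kappa|})$ there. If $G\neq0$, then by \eqref{s00} one of them is $O(e^{-\kappa^2})$ on the positive axis. This contradicts Lemma~\ref{halfplane}.
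\end{proof}

By a \emph{signed identification} we mean a unitary map $W:L^2(N)\to L^2(N')$ with $W\phi_j=\epsilon_j\phi_j'$ and $\epsilon_j=\pm1$. Applying $W$ at each radius gives a unitary map $L^2(Z)\to L^2(Z')$, also denoted by $W$.

\begin{prop}\label{cauchy}
If $M$ and $M'$ have the same resonances, there is a signed identification $W$ with the following property. For all $z$ outside a discrete set, $W$ maps the Cauchy data of the solutions of $(\Delta+z)u=0$ on $K$ onto the corresponding Cauchy data on $K'$.
\end{prop}

\begin{proof}
We first recall the argument for symmetric matrices with equal principal minors; see \cite{ES}. Work over the field of meromorphic germs at $z=0$. The minors of sizes one and two give $B'_{jj}=B_{jj}$ and $B'_{jk}=\epsilon_{jk}B_{jk}$ with $\epsilon_{jk}=\pm1$. Join distinct indices $j,k$ by an edge when $B_{jk}\not\equiv0$.

Let $I$ be the vertex set of a cycle without chords. The permutations of $I$ made of fixed points and transpositions contribute equally to $B_I$ and $B_I'$. The only other contribution is $\pm2$ times the product of the entries around the cycle. So the product of the $\epsilon_{jk}$ around the cycle is $1$. Splitting along chords extends this to all cycles. Hence there are signs $\epsilon_j$ with $\epsilon_{jk}=\epsilon_j\epsilon_k$ on every edge. For the corresponding $W$, which does not depend on $z$, we have $B'(z)=WB(z)W^{-1}$.

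By \eqref{pq}, any Cauchy datum can be written as $\sum(a_j[p_j]+b_j[q_j])\phi_j$ with $a\in H^{1/2}$ and $b\in H^{3/2}$. For small $z$, it comes from a solution on $K$ exactly when $b=-B(z)a$. So $W$ intertwines the Neumann-to-Dirichlet maps of $K$ and $K'$ for small $z\neq0$. These maps are meromorphic in $z\in\C$, and the assertion follows.
\end{proof}

\subsection{Recovery of the metric}

A signed identification is in general nonlocal, so Proposition~\ref{cauchy} does not yet identify the boundary data of the two manifolds. We give two conditions that overcome this.

Extend $r$ to a continuous proper function $\rho$ on $M$ by putting $\rho=1-\dist(\cdot,Z)$ on $K$. Let $r_*<1$ be the least number such that every inward normal geodesic from $\partial K$ minimizes the distance to $Z$ up to length $1-r_*$. Normal coordinates identify $\{\rho>r_*\}$ with $(r_*,\infty)\times N$, with $r=\rho$ and $g=dr^2+\gamma(r)$. Put $\varpi=(\det\gamma(r)/\det h_0)^{1/4}$. Multiplication by $\varpi$ is unitary onto $L^2((r_*,\infty);L^2(N))$, and it transforms $\Delta$ into
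\begin{equation}\label{P}
-\partial_r^2+P(r),\qquad P(r)=\varpi\,\Delta_{\gamma(r)}\,\varpi^{-1}+\frac{\partial_r^2\varpi}{\varpi}.
\end{equation}

\begin{defn}\label{conditions}
(a) $M$ is \emph{asymmetric} if the partition into points is its only partition into compact sets $\Gamma$ such that $\rho$ and all the functions $\dist(\cdot,\Gamma)$ are constant on each member.

(b) $M$ has a \emph{separating end} if the closed linear span of the operators $P(r)$, $r>r_*$, contains the multiplication operators by a family of real smooth functions that separates the points of $N$. The closure is taken in the norm of operators $H^2(N)\to L^2(N)$.
\end{defn}

Condition (a) excludes partitions such as the orbits of a group of isometries preserving $Z$, or the fibres of a Riemannian covering as in Sunada's construction \cite{Sun}. Condition (b) can be arranged within an arbitrarily thin collar; see Lemma~\ref{collar}.

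\begin{prop}\label{isometry}
Suppose that the conclusion of Proposition~\ref{cauchy} holds. If $M$ is asymmetric or has a separating end, then $M$ and $M'$ are isometric.
\end{prop}

\begin{proof}
We use the following consequence of finite propagation speed and Tataru's unique continuation theorem \cite{Tat,KKL}. On a complete manifold, for every nonempty open set $\Omega$ and every $t>0$,
\begin{equation}\label{control}
\overline{\operatorname{span}}\big\{\cos(\tau\sqrt\Delta)u:\ u\in L^2(\Omega),\ |\tau|<t\big\}=L^2\big(\{\dist(\cdot,\Omega)<t\}\big).
\end{equation}

\emph{Step 1: a unitary equivalence.} Let $f\in L^2(Z)$, $z>0$ and $u=(\Delta+z)^{-1}f$. The function $W(u|_Z)$ has the Cauchy data of a solution on $K'$. Gluing the two gives $(\Delta'+z)^{-1}Wf$. So the spectral measures of $f$ and $Wf$ agree. By \eqref{control}, the subspaces $L^2(Z)$ and $L^2(Z')$ are cyclic. Hence $W$ extends to a unitary map $U:L^2(M)\to L^2(M')$ with $U\Delta=\Delta'U$.

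\emph{Step 2: matched functions.} Call a real continuous function $f$ on $M$ \emph{matched} if the self-adjoint operator $UfU^{-1}$ is multiplication by a continuous function $f'$. Continuous functions of finitely many matched functions are matched, and so are uniform limits. If $f$ is matched, then $U$ maps $L^2(\{f<a\})$ onto $L^2(\{f'<a\})$. By \eqref{control}, whenever these sets are nonempty,
\begin{equation}\label{matched}
\dist(\cdot,\{f<a\})\quad\text{is matched with}\quad\dist(\cdot,\{f'<a\}).
\end{equation}
In the same way, $\dist(\cdot,Z)$ is matched with $\dist(\cdot,Z')$. Since $U=W$ on the end, $\rho$ is matched with $\rho'$. Thus $U$ and $U^{-1}$ preserve compactness of supports. They also preserve the domains of all powers of the Laplacian. Hence $UC_c^\infty(M)=C_c^\infty(M')$.

Call two points of $M$ equivalent if all matched functions agree at them. The classes are compact, since $\rho$ is matched. Each class $\Gamma$ is cut out by countably many matched functions $f_k$. It is therefore the zero set of the proper matched function
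\[
f=|\rho-\rho(\Gamma)|+\sum_k2^{-k}\min\big(1,|f_k-f_k(\Gamma)|\big).
\]
The function $f'$ is also proper. Letting $a\downarrow0$ in \eqref{matched}, we find that $\dist(\cdot,\Gamma)$ is matched with the distance to the nonempty compact set $\{f'=0\}$. In particular, the classes form a partition as in Definition~\ref{conditions}(a). If $M$ is asymmetric, they are points.

\emph{Step 3: the classes are also points if the end is separating.} For $a>r_*$ we have $\dist(\cdot,\{\rho<a\})=(\rho-a)_+$. By \eqref{matched}, the same identity holds on $M'$. Thus, for $r_*<a<1$, each point of $\partial K'$ is joined to $\{\rho'\leq a\}$ by a segment of length $1-a$. This segment minimizes the distance to $Z'$, so it is normal to $\partial K'$. Normal coordinates are therefore valid on $\{\rho'>r_*\}$, and we may use \eqref{P} on both manifolds.

On $C_c^\infty((r_*,\infty)\times N)$, the map $U$ intertwines multiplication by $r$ and also the Laplacians. So it intertwines their commutators $-2\partial_r$, and hence commutes with outward translations in $r$. Translating into $r>1$ shows that $U=W$ on all of $r>r_*$. Consequently
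\[
WP(r)W^{-1}=P'(r)\quad\text{on }C^\infty(N'),\qquad r>r_* .
\]
Let $f$ be one of the functions in Definition~\ref{conditions}(b). Then $WfW^{-1}$ is a limit of differential operators on $C^\infty(N')$, so it does not increase supports. Being bounded on $L^2$, it is multiplication by a function $f'$. As $W$ maps constants to constants, $f'$ is a constant multiple of $Wf$, and so is smooth. Hence $\chi(r)f$ is matched for every real $\chi\in C_c(1,\infty)$.

Each point $e\in Z$ is now a class, so $\dist(\cdot,e)$ is matched. These functions separate the points of $M$. Indeed, suppose that $x$ and $y$ have equal distances to all points of $Z$. Choose $e\in Z\setminus\{x\}$, and move it slightly along a minimizing geodesic toward $x$. The distance to $y$ decreases by the same amount. So this geodesic also minimizes from $e$ to $y$, and $x=y$.

\emph{Step 4: the isometry.} In both cases the matched functions separate points. By the Stone--Weierstrass theorem, conjugation by $U$ is an injective $*$-homomorphism $C_0(M)\to C_0(M')$. It sends $\chi(\rho)$ to $\chi(\rho')$, so it is nondegenerate. It is therefore given by $f\mapsto f\circ\Phi$ for a proper continuous surjection $\Phi:M'\to M$.

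Let $\Phi(y)=x$, and choose $\chi\in C_c^\infty(M)$ with $\chi(x)=1$. For every $v\in C_c^\infty(M)$,
\[
(Uv)(y)=\big(U(\chi v)\big)(y)=v(x)\,(U\chi)(y).
\]
So the restrictions of the functions in $C_c^\infty(M')$ to $\Phi^{-1}(x)$ span a space of dimension one. Hence $\Phi$ is injective. By Step~2, $\dist(\Phi(\cdot),x)$ is the distance to its own zero set $\{y\}$. Thus $\Phi$ preserves distances, and it is a Riemannian isometry by the Myers--Steenrod theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (i). By Proposition~\ref{cauchy}, $W$ carries the restriction to $Z$ of a generalized eigenfunction on $M$ to the restriction to $Z'$ of one on $M'$. This gives (iii) outside a discrete set of $\lambda$, and then for all $\lambda>0$ by continuity. Clearly (iii) implies (ii).

Assume (ii). Then $D=D'$ by \eqref{detS} and analytic continuation. By \eqref{divisor}, the function $\mu-\mu'$ has period $i\pi$. It vanishes for $|\Im\zeta|\leq\pi/2$ by Lemma~\ref{fredholm}, so (i) holds. The final assertion is Proposition~\ref{isometry}.
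\end{proof}

\section{Results}

\subsection{Statement of the main theorem}

\begin{theo}\label{main}
Let $M$ and $M'$ be manifolds with conic ends whose cross-sections are isospectral, for instance equal. Assume that the cone of $M$ is incommensurable. Then the following are equivalent.
\begin{itemize}
\item[(i)] $M$ and $M'$ have the same resonances.
\item[(ii)] $\det S(\lambda)=\det S'(\lambda)$ for all $\lambda$ in some nonempty open interval of $(0,\infty)$.
\item[(iii)] There is a signed identification $W$ such that $S'(\lambda)=WS(\lambda)W^{-1}$ for all $\lambda>0$.
\end{itemize}
If these conditions hold, and $M$ is asymmetric or has a separating end, then $M$ and $M'$ are isometric.
\end{theo}

Nothing is assumed about the topology, curvature or trapped geodesics of either manifold. The next two lemmas show that the hypotheses are easily met.

\begin{lem}\label{angle}
If $\Delta_{h_0}$ has simple spectrum, then the cone over $(N,t^{-1}h_0)$ is incommensurable for all but countably many $t>0$.
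\end{lem}

\begin{proof}
The exponents are $\ell_j(t)=(\ell_0^2+t\sigma_j)^{1/2}$. Since $\ell_0>0$, their branch points $-\ell_0^2/\sigma_j$, $j\geq1$, are distinct. So the functions $1,\ell_1(t),\ell_2(t),\dots$ are linearly independent. Each of the countably many nontrivial rational combinations is then a nonzero analytic function of $t>0$, and has countably many zeros.
\end{proof}

\begin{lem}\label{collar}
For any $0<a<1$, the metric $dr^2+r^2h_0$ has arbitrarily $C^\infty$-small perturbations, compactly supported in $(a,1)\times N$, with the following property. Every complete connected manifold that agrees with the perturbed $(a,\infty)\times N$ outside a compact set has a separating end.
\end{lem}

\begin{proof}
Fix an embedding $(f_1,\dots,f_m):N\to\mathbb R^m$ and distinct points $r_1,\dots,r_m\in(a,1)$. Choose $\chi_i\in C_c^\infty(a,1)$ with disjoint supports and $\chi_i(r)=(r-r_i)^2/2$ near $r_i$. For small $\varepsilon\neq0$, put
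\[
\gamma(r)=r^2\Big(1+\varepsilon\sum_i\chi_i(r)f_i\Big)^{4/(n-1)}h_0 .
\]
Then $r_*\leq a$ and $\varpi=r^{(n-1)/2}(1+\varepsilon\sum\chi_if_i)$. By \eqref{P},
\[
P(1)=\Delta_N+\frac{(n-1)(n-3)}4,\qquad P(r_i)=r_i^{-2}P(1)+\varepsilon f_i .
\]
So each $f_i$ lies in the span of the operators $P(r)$.
\end{proof}

\begin{cor}\label{anyinterior}
Every incommensurable cone has an arbitrarily small compactly supported perturbation $\mathcal E=((\frac12,\infty)\times N,g)$ with the following property. Every complete connected manifold that agrees with $\mathcal E$ outside a compact set is determined up to isometry by its resonances, and by its scattering phase, among all manifolds with the same cone at infinity.
\end{cor}

\begin{proof}
Combine Theorem~\ref{main} with Lemma~\ref{collar}.
\end{proof}

\subsection{Generic metrics and unknown cones}

We now drop the assumption that the cross-sections are isospectral. By \eqref{pq} and \eqref{defA}, there is a harmonic function $u_j$ on $M$ with
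\begin{equation}\label{harmonic}
u_j=\frac{r^{\ell_j-\ell_0}}{2\ell_j}\phi_j-\sum_kB_{kj}(0)\,r^{-\ell_k-\ell_0}\phi_k\qquad\text{on }Z .
\end{equation}
We call $M$ \emph{nondegenerate} if $B_{jj}(0)\neq0$ for all $j\geq1$.

\begin{lem}\label{exponents}
Two nondegenerate manifolds with incommensurable cones and the same resonances have the same dimension and isospectral cross-sections.
\end{lem}

\begin{proof}
Fix $j\geq1$. By incommensurability, the monomials in $\log J$ whose exponents are rational multiples of $\ell_j$ are the powers of $\kappa^{2\ell_j}$ alone. By \eqref{w} and \eqref{F}, these terms sum to $\log(1+\beta_jB_{jj}(0)\kappa^{2\ell_j})$. So the exponents of $\log J$ in $\Q\ell_j$ are exactly the numbers $2k\ell_j$ with $k\geq1$. The corresponding statement holds for $J'$.

These exponents are irrational. By Proposition~\ref{finite}, all but finitely many of them occur in $\log J'$. Hence $\ell_j$ is a combination of $1,\ell_1',\ell_2',\dots$ with nonnegative rational coefficients. By symmetry, the two linearly independent families generate the same convex cone over $\Q$. They therefore have the same extreme rays, so $\Q\ell_j=\Q\ell_i'$ for some $i\geq1$. By Proposition~\ref{finite} again, the progressions $\{2k\ell_j\}_{k\geq1}$ and $\{2k\ell_i'\}_{k\geq1}$ differ by a finite set. This forces $\ell_j=\ell_i'$.

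Thus $\{\ell_j\}_{j\geq1}=\{\ell_j'\}_{j\geq1}$. Weyl's law gives $n=n'$, and then $\sigma_j=\sigma_j'$ for all $j$.
\end{proof}

Let $K$ be any compact connected manifold of dimension $n\geq3$ with nonempty connected boundary $N$, and let $M=K\cup((1,\infty)\times N)$. Let $\cG(M)$ be the set of smooth metrics on $M$ that equal $dr^2+r^2h_0$ for $r\geq1$, for some $h_0$. With the $C^\infty$ topology on $K$, it is a Baire space.

\begin{theo}\label{generic}
Let $\cG_0(M)\subset\cG(M)$ be the set of nondegenerate metrics with an incommensurable cone and a separating end. Then $\cG_0(M)$ is residual, and in particular dense.

Let $g\in\cG_0(M)$, and let $(M',g')$ be a manifold with a conic end that has the same resonances, or the same scattering phase on an interval. Then $(M',g')$ is isometric to $(M,g)$ in each of the following cases:
\begin{itemize}
\item[(a)] the cross-section of $M'$ is isometric, or merely isospectral, to that of $M$;
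\item[(b)] $g'\in\cG_0(M')$, where the dimension, topology and cross-section of $M'$ are arbitrary.
\end{itemize}
\end{theo}

\begin{proof}
The proof that (ii) implies (i) in Theorem~\ref{main} does not use isospectrality. So we may assume that the resonances agree. Case (a) is then Theorem~\ref{main}, and case (b) reduces to it by Lemma~\ref{exponents}. We check that each of the three conditions defining $\cG_0(M)$ is residual.

\emph{Incommensurability.} The eigenvalues $\sigma_j$ depend continuously on $g$, so the failure of a given rational relation is an open condition. Metrics $h_0$ with simple spectrum are dense, by Uhlenbeck's theorem \cite{Uhl}. A small change of $h_0$ is realized by a small change of $g$. Lemma~\ref{angle} now shows that the incommensurable metrics form a dense $G_\delta$.

\emph{Separating end.} Fix the embedding $(f_i)$ used in Lemma~\ref{collar}. Let $\mathcal O_k$ be the set of metrics for which each $f_i$ lies at distance less than $1/k$ from the span of the $P(r)$, $r>r_*$. Only finitely many radii are needed to witness this condition. The normal exponential map remains an embedding on a closed collar containing these radii when $g$ is perturbed, and there $P(r)$ depends continuously on $g$. So $\mathcal O_k$ is open.

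Every $g\in\cG(M)$ agrees with its cone to infinite order at $r=1$. By a cutoff, it is a $C^\infty$ limit of metrics that are conic on a neighborhood of $r\geq1$. Applying Lemma~\ref{collar} to these metrics shows that $\bigcap_k\mathcal O_k$ is dense.

\emph{Nondegeneracy.} Fix $j\geq1$. On the open dense set where $\sigma_j$ is simple, $B_{jj}(0)$ depends continuously on $g$. Replace $g$ by $(1+t\chi)^{2/(n-2)}g$, where $\chi\geq0$ is smooth, nonzero and supported in the interior of $K$. This multiplies the Dirichlet energy density by $1+t\chi$. Green's formula and \eqref{harmonic} give
\[
\Big|\partial_tB_{jj}(0)\big|_{t=0}\Big|=\int_M\chi\,|du_j|^2 .
\]
The integral is positive by unique continuation, since $u_j$ is not constant. So the condition $B_{jj}(0)\neq0$ holds on an open dense set. Intersecting over $j$ completes the proof.
\end{proof}

\section{Discussion}

On an incommensurable cone each angular channel carries its own power of $\lambda$. This is why one function of one variable can determine a metric in $n$ variables. On a Euclidean end the exponents are all congruent modulo $1$, and the minors in \eqref{F} cannot be separated. This is consistent with the counterexamples in \cite{GPS}. Metrics on the sphere with incommensurable cones nevertheless exist arbitrarily close to the round one. The argument uses the resonances on all sheets, or exact knowledge of the phase on an interval, and it gives no stability estimate.

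Three questions are left open. We do not know whether the conditions of Definition~\ref{conditions} can be omitted when the two cross-sections are isometric. We have not excluded that a generic manifold shares its resonances with a non-generic one whose cross-section has a different spectrum. Finally, our results concern $p=0$. For Maxwell's equations, where $n=3$ and $p=1$, Hodge duality on $N$ gives the two nonharmonic tangential channels of \cite{CW} the same exponents, so a further idea is needed to separate them.

\section{Appendix}

\subsection{Bessel functions}\label{bessel}

Recall that $\ell_0=n/2-1$, and put
\[
f_\ell(z,r)=\Gamma(1+\ell)\Big(\frac\kappa2\Big)^{-\ell}r^{-\ell_0}I_\ell(\kappa r)
=r^{\ell-\ell_0}\sum_{k\geq0}\frac{(zr^2/4)^k}{k!\,(1+\ell)_k},\qquad p_\ell=\frac{f_\ell}{2\ell}.
\]
The formula $K_\ell=\pi(I_{-\ell}-I_\ell)/(2\sin\pi\ell)$ \cite[10.27.4]{NIST} gives
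\[
k_\ell:=\frac2{\Gamma(\ell)}\Big(\frac\kappa2\Big)^\ell r^{-\ell_0}K_\ell(\kappa r)=f_{-\ell}+\eta_\ell\Big(\frac\kappa2\Big)^{2\ell}p_\ell,
\qquad \eta_\ell=\frac{-2\pi}{\Gamma(\ell)^2\sin\pi\ell}.
\]
To remove the small divisor, let $m\geq1$ be an integer, and for $|\ell-m|\leq1/2$ set
\[
w_\ell=\eta_\ell\Big(\Big(\frac\kappa2\Big)^{2\ell}-\Big(\frac\kappa2\Big)^{2m}\Big),\qquad
q_\ell=k_\ell-w_\ell p_\ell=f_{-\ell}+\eta_\ell\Big(\frac z4\Big)^mp_\ell .
\]
Both are holomorphic in $\ell$ on this disc, including at $\ell=m$, and $q_\ell$ is entire in $z$. We obtain $p_j,q_j,k_j,w_j$ by taking $\ell=\ell_j$. There is one exception: for $j=0$ and $n$ odd, we take $q_0=f_{-\ell_0}$ and $w_0=\eta_{\ell_0}(\kappa/2)^{n-2}$. This gives \eqref{pq} and \eqref{w}.

Write $\|f\|_j=|f(1)|+|\partial_rf(1)|/\ell_j$. For $\tau\geq1$ and $|z|\leq e^{2\tau}$, we claim that
\begin{equation}\label{estq}
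\|\ell_jp_j\|_j+\|q_j\|_j\leq\exp(e^{C\tau}),\qquad
\|q_j-r^{-\ell_j-\ell_0}\|_j\leq\frac{e^{C\tau}}{\ell_j}\quad\text{if }\ell_j\geq e^{C\tau}.
\end{equation}
The bound for $p_j$ is immediate from the series. For $q_j$, the maximum principle reduces the claim to complex $\ell$ on the circle $|\ell-m|=1/2$. There $|\sin\pi\ell|$ is bounded below, so $|\eta_\ell(z/4)^m|\leq C|z|^m|\Gamma(\ell)|^{-2}$. For every integer $\nu\geq1$ we also have $|\nu-\ell|\geq1/2$ and $\nu|\nu-\ell|\geq|\ell|/4$. The $k$th term in the series for $f_{-\ell}(z,1)$ is therefore bounded both by $|z|^k/k!$ and by $(|z|/|\ell|)^k$. Differentiation in $r$ multiplies this term by $2k-\ell-\ell_0$. Summing over $k$ and using Stirling's formula gives \eqref{estq}.

Finally, the mean value theorem in the exponent gives, for all $\zeta$,
\begin{equation}\label{estw}
|w_j(\zeta)|\leq C(1+|\zeta|)\,\frac{|\kappa|^{2\ell_j}+|\kappa|^{2m_j}}{\Gamma(\ell_j)^2},
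\end{equation}
where for $j=0$ we read $m_0=\ell_0$.

\subsection{Decay in a half-plane}

\begin{lem}\label{halfplane}
Let $f$ be holomorphic near $\Re\kappa\geq1$ and $O(e^{C|\kappa|})$ there. If $f(\kappa)=O(e^{-\kappa^2})$ as $\kappa\to+\infty$, then $f=0$.
\end{lem}

\begin{proof}
By Stirling's formula, there is an integer $m$ such that $|f(\kappa)\Gamma(\kappa)^m|\leq C_0$ on $\Re\kappa=1$. For $a>0$, consider $f(\kappa)\Gamma(\kappa)^me^{a(\kappa-1)}$. It has order less than $2$, and it is bounded on that line and on $[1,\infty)$. By the Phragm\'en--Lindel\"of principle in the two quadrants, it is bounded in the half-plane. It is therefore bounded there by $C_0$. Let $a\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BY} D. Baskin and M. Yang, \emph{Scattering resonances on truncated cones}, Pure Appl. Anal. \textbf{2} (2020).

\bibitem{Bel} M. I. Belishev, \emph{A unitary invariant of a semi-bounded operator in reconstruction of manifolds}, J. Operator Theory \textbf{69} (2013).

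\bibitem{BK} M. I. Belishev and Y. V. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations \textbf{17} (1992).

\bibitem{BJP} D. Borthwick, C. Judge and P. Perry, \emph{Selberg's zeta function and the spectral geometry of geometrically finite hyperbolic surfaces}, Comment. Math. Helv. \textbf{80} (2005).

\bibitem{CW} N. Charalambous and A. Waters, \emph{The scattering matrix for the $p$-form Laplacian on asymptotically conic manifolds}, arXiv:2608.22984.

\bibitem{Chr} T. Christiansen, \emph{Weyl asymptotics for the Laplacian on asymptotically Euclidean spaces}, Amer. J. Math. \textbf{121} (1999).

\bibitem{DH} K. Datchev and H. Hezari, \emph{Inverse problems in spectral geometry}, in Inverse Problems and Applications: Inside Out II, Cambridge Univ. Press, 2013.

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.

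\bibitem{ES} G. M. Engel and H. Schneider, \emph{Matrices diagonally similar to a symmetric matrix}, Linear Algebra Appl. \textbf{29} (1980).

\bibitem{GPS} C. Gordon, P. Perry and D. Schueth, \emph{Isospectral and isoscattering manifolds: a survey of techniques and examples}, Contemp. Math. \textbf{387} (2005).

\bibitem{GS} B. Gutkin and U. Smilansky, \emph{Can one hear the shape of a graph?}, J. Phys. A \textbf{34} (2001).

\bibitem{HZ} A. Hassell and M. Zworski, \emph{Resonant rigidity of $S^2$}, J. Funct. Anal. \textbf{169} (1999).

\bibitem{IK} H. Isozaki and E. Korotyaev, \emph{Inverse resonance scattering on rotationally symmetric manifolds}, Asymptot. Anal. \textbf{125} (2021).

\bibitem{IL} H. Isozaki and M. Lassas, \emph{Inverse scattering on non-compact manifolds with general metric}, arXiv:2004.06431.

\bibitem{JSB} M. S. Joshi and A. S\'a Barreto, \emph{Recovering asymptotics of metrics from fixed energy scattering data}, Invent. Math. \textbf{137} (1999).

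\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem{Kor} E. Korotyaev, \emph{Inverse resonance scattering on the half line}, Asymptot. Anal. \textbf{37} (2004).

\bibitem{Lev} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions}, Amer. Math. Soc., 1980.

\bibitem{MZ} R. Melrose and M. Zworski, \emph{Scattering metrics and geodesic flow at infinity}, Invent. Math. \textbf{124} (1996).

\bibitem{NIST} \emph{NIST Digital Library of Mathematical Functions}, \texttt{dlmf.nist.gov}.

\bibitem{Par} L. Parnovski, \emph{Scattering matrix for manifolds with conical ends}, J. London Math. Soc. \textbf{61} (2000).

\bibitem{PZ} V. Petkov and M. Zworski, \emph{Semi-classical estimates on the scattering determinant}, Ann. Henri Poincar\'e \textbf{2} (2001).

\bibitem{Sun} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. \textbf{121} (1985).

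\bibitem{Tat} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995).

\bibitem{Uhl} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. \textbf{98} (1976).

\bibitem{Vod} G. Vodev, \emph{Sharp bounds on the number of scattering poles in even-dimensional spaces}, Duke Math. J. \textbf{74} (1994).

\bibitem{Zel} S. Zelditch, \emph{The inverse resonance problem for $\mathbb Z_2$-symmetric analytic obstacles in the plane}, IMA Vol. Math. Appl. \textbf{137} (2004).

\end{thebibliography}

\end{document}
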